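\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\WW}{\mathbb W}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathsf C}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Min}{Min}
\setlist{leftmargin=*,itemsep=2pt,topsep=4pt}

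\title[Non-vanishing and complements in large characteristic]{Effective non-vanishing and complements for Fano type varieties in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $(X,B)$ be a projective log canonical pair such that $X$ is of Fano type, $-(K_X+B)$ is nef and $rB$ is integral. We prove that $|-N(K_X+B)|$ is nonempty in all sufficiently large characteristics, where $N$ and the characteristic bound depend only on $\dim X$ and $r$. This extends Birkar's effective non-vanishing theorem to large characteristic in every dimension, and it bounds the index of log Calabi--Yau pairs of Fano type. We obtain bounded complements for exceptional pairs, and whenever $-(K_X+B)$ has Iitaka dimension at most two. Neither resolution of singularities nor the minimal model program is assumed in positive characteristic.
\end{abstract}
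\maketitle
\tableofcontents

\section{Introduction}

On a smooth del Pezzo surface, Riemann--Roch produces an anticanonical curve. Singularities can destroy it. A general hypersurface of degree $256$ in $\PP(13,35,81,128)$ is a klt del Pezzo surface with $|-mK_X|=\emptyset$ for $0<m<13$ \cite{JK}. The first step in constructing a complement is therefore to find a member of $|-mK_X|$ with $m$ bounded in terms of the dimension. Klt Fano varieties do not form a bounded family, and their volumes can be arbitrarily small. In characteristic zero Birkar nevertheless proved such a bound, together with Shurokov's conjecture on complements \cite[Theorems~1.1 and~1.7]{Bir}.

In large characteristic, Jiang treated threefolds fibered over a curve or a surface \cite{J1}. The remaining projective threefolds were settled by Liu and Jiang \cite{Liu,J2}. These proofs use resolution, the threefold minimal model program and lifting from surfaces. Here we work in arbitrary dimension.

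Log canonical (lc) and klt are tested on all prime divisors of normal birational models. A projective variety $X$ is \emph{of Fano type} if $(X,\Gamma)$ is klt and $-(K_X+\Gamma)$ is ample for some rational boundary $\Gamma$. A \emph{monotonic $N$-complement} of $(X,B)$ is a boundary $B^+\geq B$ with $(X,B^+)$ lc and $N(K_X+B^+)\sim0$.

\begin{theorem}[Effective non-vanishing]\label{main:nv}
For positive integers $n$ and $r$ there are integers $N(n,r)$ and $p_0(n,r)$, with $r\mid N$, having the following property. Let $(X,B)$ be a projective lc pair of dimension $n$ over an algebraically closed field of characteristic $p>p_0$. Suppose that $X$ is of Fano type, $rB$ is integral and $-(K_X+B)$ is nef. Then
\[
H^0\bigl(X,-N(K_X+B)\bigr)\neq0.
\]
\end{theorem}

\begin{corollary}\label{main:cor}
Every klt Fano $n$-fold in characteristic $p>p_0(n,1)$ has $|-N(n,1)K_X|\neq\emptyset$. If $K_X+B\equiv0$ in Theorem~\ref{main:nv}, then $N(n,r)(K_X+B)\sim0$.
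\end{corollary}

\begin{theorem}[Complements]\label{main:comp}
The integers $N$ and $p_0$ can be chosen so that a pair as in Theorem~\ref{main:nv} has a monotonic $N$-complement in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item The Iitaka dimension of $-(K_X+B)$ is at most two. This holds if $K_X+B\sim_{\Q,Z}0$ for a contraction $X\to Z$ with $\dim Z\leq2$.
\item The pair $(X,B+P)$ is lc for every effective $P\sim_\Q-(K_X+B)$. This holds if $(X,B)$ is exceptional.
\end{enumerate}
\end{theorem}

For finite coefficient sets, part (a) extends \cite[Theorem~1.1 and Corollary~1.2]{J1} from threefolds to all dimensions. We do not prove the full conjecture on complements: outside (a) and (b), the divisor in Theorem~\ref{main:nv} is not shown to be log canonical. We also do not treat infinite hyperstandard sets, and our bounds are not explicit.

\medskip
\paragraph{\textbf{Outline of the argument}}
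We record a pair by a list of divisorial conditions on pluricanonical forms. Its anticanonical ring is stable under the Cartier operator. Suppose that the ring first becomes birational in a very large degree $c$. In Section~\ref{sec:fibration} we use stability to construct a separable fibration with bounded generic fibre, on which the anti-log canonical series has size $O(1/c)$. In Section~\ref{sec:fibre} we show that this fibre carries a log Calabi--Yau form of bounded index.

A bounded fibre belongs to a family defined in characteristic zero, where the moduli part is semiample \cite{BFMT}. In Section~\ref{sec:descent} we show that the base is again of Fano type, after a small decrease of its boundary and moduli part. Induction then produces a section. The main substitute for vanishing theorems is Lemma~\ref{lem:M}, which extracts a valuation of small log discrepancy from a Cartier stable ring.

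Several steps have earlier models. Fibrations arising from gaps in multiplicities appear in characteristic zero in \cite{EKL,HK,AI}. The socle construction in Section~\ref{sec:fibration} is in the spirit of \cite{CTX} and of $F$-adjunction \cite{Sch}. The Diophantine arguments adapt Shokurov's asymptotic saturation \cite{Sho}. The averaging of two valuations follows \cite{XZ}, and descent of Fano type in characteristic zero is proved in \cite{PS}.

\section{Preliminaries}

The field $k$ is algebraically closed of characteristic $p$, and $q$ denotes a power of $p$. Valuations are real valued and trivial on $k$.

\subsection{Forms and log discrepancies}
Let $L$ be a function field of dimension $d$ over a perfect field. A \emph{form} is a product $\Omega=f\omega_0$, where $\omega_0$ is a nonzero rational $d$-form and $f\in L^*\otimes\Q$. Its \emph{index} is the least $m>0$ for which $f^m$ comes from $L^*$. If the index divides $q-1=p^e-1$, the iterated Cartier operator gives a $q^{-1}$-linear map
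\[
\phi_\Omega(g)=C^e(gf^{1-q}\omega_0)/\omega_0 .
\]
Following \cite{Can}, for a valuation $w$ of $L$ put
\[
A_\Omega(w)=\inf_q\frac1{q-1}\sup_g\bigl(w(g)-q\,w(\phi_\Omega g)\bigr).
\]
The expression under the infimum does not increase when $q$ is replaced by a power. We have $A_{f\Omega}=A_\Omega+w(f)$, which extends the definition to every index.

A $p$-basis $x=(x_1,\dots,x_d)$ is a \emph{log basis} for $w$ if the monomials $x^\alpha$, $0\leq\alpha_j<q$, are $w$-orthogonal over $L^q$ for all $q$. We use three facts.
\begin{enumerate}[label=(F\arabic*)]
\item Always $A_{d\log x}(w)\geq0$, since $\phi_{d\log x}(1)=1$. Equality holds for a log basis.
\item An Abhyankar valuation over $k$ is monomial on a regular local model, where any finite set of functions can be made monomial \cite{KK}. It therefore has a log basis, and $A_\Omega$ is the usual log discrepancy of the sub-pair with boundary $-\Div\Omega$.
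\item Adjoining the new variables to a log basis gives a log basis for a Gauss extension. A log basis remains one in a field extension of degree less than $p$, since the extension of graded residue fields has degree prime to $p$.
\end{enumerate}

Let $K/\kappa$ be a regular extension of function fields over $k$ and let $\omega$ be a relative form. For an Abhyankar valuation $D$ of $K$, set
\[
A_\omega(D)=A_{\omega_T\wedge\omega}(D)-A_{\omega_T}(D|_\kappa),
\]
where $\omega_T$ is any form on $\kappa$. We write $\bar A_\omega$ for the log discrepancy on $K\otimes_\kappa\bar\kappa$ over $\bar\kappa$. If $\omega_T=d\log t$, then
\begin{equation}\label{eq:relative}
\phi_\omega(g\otimes a)=\sum_{0\leq\alpha_j<q}\phi_{\omega_T\wedge\omega}(gt^{-\alpha})\otimes(t^\alpha a)^{1/q}.
\end{equation}
Let $\bar u$ extend $D|_\kappa$ to $\bar\kappa$. Denote by $D_{\bar u}(g)$ the supremum of $\min_j(D(g_j)+\bar u(a_j))$ over all expressions $g=\sum g_j\otimes a_j$. Taking $t$ to be a log basis in \eqref{eq:relative} gives
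\begin{equation}\label{eq:tensor}
q\,D_{\bar u}(\phi_\omega g)\geq D_{\bar u}(g)-(q-1)A_\omega(D).
\end{equation}

\subsection{Bounded sequences}
We argue with sequences of examples, indexed by $i$, in which $p\to\infty$. Fix a nonprincipal ultrafilter and suppress $i$. Assertions, limits and the symbols $O$ and $o$ refer to this ultrafilter. Constants denoted by $C$, and the meaning of ``large $q$'', may depend on $i$.

An object is \emph{bounded} if it is given by boundedly many polynomials of bounded degree. It then defines an object over the ultraproduct of the ground fields, which has characteristic zero. Conversely, any finite construction over the ultraproduct yields bounded objects. In particular, bounded pairs have bounded log resolutions. On a bounded smooth projective variety, $\deg g$ denotes the degree of the polar divisor of $g$ for a bounded polarization. A change of bounded model changes it by a bounded factor.

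We use the following results in characteristic zero.
\begin{enumerate}[label=(Z\arabic*)]
\item A projective $\Q$-factorial dlt pair of numerical log Kodaira dimension zero has a good minimal model \cite{Gon}.
\item The moduli part of an lc-trivial fibration is b-semiample if the boundary is effective on the generic fibre \cite[Theorem~1.5]{BFMT}. It commutes with generically finite base change \cite{Amb,FG}.
\item A projective family with a marked divisor becomes semistable after an alteration of the base and a modification \cite{AK,ADK,ALT}. Thus both spaces are smooth with snc boundaries, the boundary contains the marked and exceptional loci, and the morphism is \'etale locally given by $t_a=\prod_bx_{ab}$ in disjoint sets of coordinates.
\end{enumerate}

\subsection{Systems of divisorial conditions}

\begin{definition}
A \emph{system of index $r$} on a function field $K/k$ consists of:
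\begin{itemize}
\item a set $\DD$ of $\Z$-valued divisorial valuations, not necessarily primitive, differing by a finite set from the prime divisors of a normal projective model;
\item a finite-dimensional $k$-space $V\subset K$ containing $1$, for which we put $\mu(w)=\frac1r\max_{f\in V}(-w(f))$;
\item a finitely supported function $\beta:\DD\to\frac1r\Z$ with $\beta\geq\mu$.
\end{itemize}
For $0<s\leq1$, an \emph{$s$-section} is a form $\Omega$ such that
\[
A_\Omega(D)+s\beta(D)\leq1\qquad(D\in\DD).
\]
A $1$-section is \emph{lc} if $A_\Omega+\mu\geq0$ on all divisorial valuations. The system is \emph{$s$-Fano} if the following hold.
\begin{description}
\item[Big] For every finite subset of $\DD$, some $s$-section satisfies the inequalities strictly on that subset.
\item[Klt] For every nontrivial Abhyankar valuation $w$, some $s$-section has $A_\Omega(w)+s\mu(w)>0$.
\end{description}
\end{definition}

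Here $\mu$ represents a moduli part and $\beta-\mu$ a boundary. An $s$-Fano system is $t$-Fano for $t<s$: replace $\Omega$ by $\Omega f^{-(s-t)/r}$ with $f\in V$ general. The main theorems will follow from the next statement, proved in Sections~\ref{sec:fibration}--\ref{sec:descent}.

\begin{theorem}[Reduction]\label{thm:reduction}
Consider a sequence of $s$-Fano systems of fixed dimension $n$ and index $r$, with $s\to1$ and $p\to\infty$. One of the following holds.
\begin{enumerate}[label=(\roman*)]
\item There are $1$-sections of index dividing a fixed integer $N$, and the ratios of their $N$-th powers generate $K$ over $k$.
\item There are a subfield $\kappa$ of smaller dimension, an $s'$-Fano system on $\kappa$ of bounded index with $s'\to1$, and a relative form $\omega$ of bounded index. The map $\Omega\mapsto\Omega\wedge\omega$ takes $1$-sections to $1$-sections, and lc $1$-sections to lc $1$-sections.
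\end{enumerate}
\end{theorem}

Fix a rational top form $\omega_0$ and write $T=\omega_0^{-1}$. Put
\[
R_{m,j}=\{fT^m: D(f)\geq m(A_{\omega_0}(D)-1)+jr\beta(D)\text{ for all }D\in\DD\},
\]
and $R=\bigoplus R_{m,j}S^j\subset K[T^{\pm1},S^{\pm1}]$. For $m>0$, a nonzero $\sigma$ lies in $R_{m,j}$ exactly when $\sigma^{-1/m}$ satisfies the inequalities of a $(jr/m)$-section. We have $VS^{-1}\subset R$. Define
\[
\CC_q(fT^{qm+q-1}S^{qj})=\phi_{\omega_0}(f)T^mS^j,
\]
and let $\CC_q$ vanish in the other degrees. The defining inequality loses at most $(q-1)/q$ under this map, and its terms are integers. Hence
\begin{equation}\label{eq:stable}
\CC_q(R)\subset R.
\end{equation}

\subsection{Skeleta}
Spread a fixed projective semistable family out over some $\Z[1/m]$. Let $F$ be its fibre over an interior point with values in an algebraically closed field $k_1$, and let $F^\circ$ be the complement of the boundary. Fix a valuation $\bar v$ of $k_1$. We recall the skeleton construction; see \cite{Ber,GRW}.

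The skeleton $\Sk(\bar v)$ is a connected finite polyhedral complex of valuations $w_\xi$ of $k_1(F)$. Its faces have the form $\{\xi\geq0:\sum_b\xi_{ab}=\bar v(t_a)\}$, with a free nonnegative coordinate for each horizontal boundary component. There is a continuous retraction $w\mapsto w_\xi$ from the space of all extensions of $\bar v$.

Each $w$ is centred in one of finitely many fixed affine charts $\mathcal U$. On $\mathcal U\cap F^\circ$ there are units $x_1,\dots,x_d$ such that $d\log x$ generates the relative log canonical sheaf of $\mathcal U$. The valuation $w_\xi$ extends the Gauss valuation of $k_1(x)$ with weights $w(x_j)$, and $w\geq w_\xi$ on $\OO(\mathcal U\cap F^\circ)$. Put $\eta(w)=A_{d\log x}(w)$. When $\bar v$ is trivial, all this applies to any bounded log smooth pair.

\begin{lemma}\label{lem:izumi}
Let $g$ be a positive rational power of a nonzero element of $\OO(F^\circ)$. Then $w_\xi(g)$ is Lipschitz on each face with constant $O(\deg g)$, and
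\[
0\leq w(g)-w_\xi(g)\leq O(\deg g)\,\eta(w).
\]
\end{lemma}
\begin{proof}
We may assume $g\in\OO(F^\circ)$. Its minimal polynomial over $k_1(x)$ has coefficients of degree $O(\deg g)$. The continuous function $w_\xi(g)$ takes its values among the Newton slopes of this polynomial, which gives the Lipschitz bound.

On $\mathcal U\cap F^\circ$, the function $g$ divides a polynomial $Q(x)$ of degree $m=O(\deg g)$, namely an equation of the pushforward of its zero divisor. It suffices to treat $Q$. Let $x^u$ be a vertex monomial of its initial form, and put $a=\lfloor(q-1)/m\rfloor$. The coefficient $b$ of $x^{au}$ in $Q^a$ satisfies $w(bx^{au})=aw_\xi(Q)$, and $\phi_{d\log x}(Q^ax^{-au})=b^{1/q}$. Letting $q\to\infty$ gives $w(Q)-w_\xi(Q)\leq m\eta(w)$.
\end{proof}

\section{Valuations from Cartier stable rings}

Let $L$ be a function field over an algebraically closed field $k_1$. Fix a nonzero $q^{-1}$-linear map $\phi_0$ on $L$ and $u_0\in\Z^l$. On $L[Z_1^{\pm1},\dots,Z_l^{\pm1}]$ put $\phi(fZ^{qu+u_0})=\phi_0(f)Z^u$, and let $\phi$ vanish in the other degrees. We consider only homogeneous elements. A valuation of this ring is a valuation of $L$ together with real weights for the $Z_j$.

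\begin{lemma}\label{lem:M}
Let $A$ be a graded subring with $\phi(A)\subset A$. Suppose that $A[1/a_0]\supset\OO(Y)[Z^{\pm1}]$ for some $0\neq a_0\in A$ and some affine model $Y$ of $L$. Let $w_0$ be a valuation with $w_0\geq0$ on $A$ and $w_0(g)<0$. Then there is a valuation $w$ with $w\geq0$ on $A$, $w(g)<0$, and
\begin{equation}\label{eq:M}
w(x)>0\quad\Longrightarrow\quad w(\phi x)\geq0 .
\end{equation}
\end{lemma}
\begin{proof}
Shrinking $Y$ and enlarging $a_0$, we may assume that $Y$ is smooth and $\phi_0$ generates its module of $q^{-1}$-linear maps. Then $\OO(Y)$ has no nonzero proper $\phi_0$-stable ideal.

\emph{Step 1. Complete integral closure.} Let $\tilde A$ be the ring of those $x$ for which $J_x=\{a:aA[x]\subset A\}$ is nonzero. It is closed under taking roots, and $w_0\geq0$ on it. The identity $x^j\phi(a)=\phi(x^{qj}a)$ shows that $J_x$ is $\phi$-stable. For $a\in J_x$ we then have $\phi(x)a=\phi(xa^q)\in J_x$. Thus $\tilde A$ is $\phi$-stable.

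\emph{Step 2. A tangent functional.} Let $G$ be a multiplicative group generated by finitely many elements of $A$ and containing $a_0$ and $g$. Let $\mathfrak C\subset G\otimes\R$ be the closed cone spanned by $G\cap\tilde A$. It has nonempty interior, and the elements of $G$ mapping to its interior lie in $\tilde A$.

Fix $b>0$ with $w_0(a_0g^b)<0$, so that $a_0g^b\notin\mathfrak C$. A closed convex set with interior is the intersection of its tangent half-spaces \cite[Theorem~18.8]{Roc}. Hence some boundary point $u$ has a unique supporting functional $w_G$, up to scaling, with $w_G(a_0g^b)<0$. By Dirichlet's theorem, choose $u_j\in G$ and $t_j\to\infty$ with $u_j-t_ju\to0$ in $G\otimes\R$.

If $w_G(x)>0$, then $xu_j$ and $xu_j^q$ are interior points for large $j$. Therefore $\phi(x)u_j=\phi(xu_j^q)\in\tilde A$. Since $w_G(u_j)\to0$, we get \eqref{eq:M} whenever $x$ and $\phi x$ lie in $G$. In the same way, a sum of elements of positive value has nonnegative value, provided that the terms and the sum lie in $G$.

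\emph{Step 3. Passing to the limit.} Take an ultralimit over the directed set of groups $G$. We obtain a homomorphism $w$ on all nonzero homogeneous elements, with values in an ordered extension field of $\R$, and with the same properties. Normalize it by $w(g)=-1$. Then $0\leq w(a_0)<b$, so each element of $A[1/a_0]$ has value bounded below by an integer.

Consider the elements of $\OO(Y)$ whose value exceeds every integer. Multiplying by powers of $g$ and using Step 2, we see that they form a proper $\phi_0$-stable ideal. This ideal is zero. So all values are finite, and we replace $w$ by its standard part. If $x\in L$ and $w(x)\geq0$, every term of $(1+x)^jg^{-1}$ has positive value. Thus $jw(1+x)\geq-1$ for all $j$, and $w$ is a valuation.
\end{proof}

\begin{corollary}\label{cor:M}
Let $\bar v$ be a valuation of $k_1$, and let $\Omega$ be a form of index dividing $q-1$. Let $G_m^\lambda\subset L$, for $m\in\Z_{\geq0}$ and $\lambda\in\R$, be additive groups decreasing in $\lambda$ such that
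\[
G_m^\lambda G_{m'}^{\lambda'}\subset G_{m+m'}^{\lambda+\lambda'},\qquad
\phi_\Omega\bigl(G_{qm}^{q\lambda+(q-1)\alpha}\bigr)\subset G_m^\lambda,\qquad
a\in G_0^{\bar v(a)}\ \ (a\in k_1^*).
\]
Suppose that $\bigcup_\lambda G_1^\lambda$ contains $1$ and generates $L$, and that a valuation $w_0$ satisfies $w_0+b_0m\geq\lambda$ on every $G_m^\lambda$. Given $\tau>0$ and $0\neq g\in\bigcup_\lambda G_{m_0}^\lambda$, there are an extension $w$ of $\bar v$ and $b\in\R$ with
\[
A_\Omega(w)\leq\alpha+\tau,\qquad w+bm\geq\lambda\text{ on }G_m^\lambda,\qquad w(g)+bm_0\leq w_0(g)+b_0m_0+\tau .
\]
\end{corollary}
\begin{proof}
For a large integer $M$, put $l_0=\lceil(q-1)\alpha M\rceil$ and
\[
A=\bigoplus G_m^{l/M}X^mZ^{-l},\qquad \phi(fX^{qm}Z^{-ql-l_0})=\phi_\Omega(f)X^mZ^{-l}.
\]
Set $w_0(X)=b_0$ and $w_0(Z)=1/M$. Apply Lemma~\ref{lem:M} to $gX^{m_0}Z^{-l}$, where $l$ is the least integer making its $w_0$-value negative. This element lies in $A$ after multiplication by a power of $Z$, so $w(Z)>0$. Normalize $w(Z)=1/M$ and put $b=w(X)$.

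Taking powers gives the second inequality and $w|_{k_1}=\bar v$. The third follows from the choice of $l$. Finally, given $f$, choose $l$ with $0<w(f)-(ql+l_0)/M\leq q/M$. Then \eqref{eq:M} gives $w(f)-qw(\phi_\Omega f)\leq(l_0+q)/M$.
\end{proof}

Apply the corollary to $G_m^\lambda=\{D_{\bar u}\geq\lambda\}$, with $w_0$ any common extension of $D$ and $\bar u$. By \eqref{eq:tensor}, a relative form $\omega$ of index prime to $p$ satisfies
\begin{equation}\label{eq:absgeo}
A_\omega(D)\geq\inf\{\bar A_\omega(w): w\text{ extends }\bar u\}.
\end{equation}

\section{A fibration with bounded fibres}\label{sec:fibration}

We now work in the setting of Theorem~\ref{thm:reduction} and assume that (i) fails. Decreasing $s$, we may assume that it is rational with denominator prime to $p$, and that the system is $s^+$-Fano for some $s^+>s$. Write
\[
a_\Omega=A_\Omega+s\mu,\qquad W_m=R_{m,\lceil sm/r\rceil}.
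\]
The $W_m$ form a graded ring. By bigness, any finite subset of $K$ consists of ratios of elements of $W_m$, with a common denominator, for all large $m$.

Call $N$ \emph{admissible} if $N=\lfloor jr/s\rfloor$ for an integer $j>0$. Admissible integers have bounded gaps. Since $sN\leq jr<s(N+1)$, \eqref{eq:stable} gives
\begin{equation}\label{eq:admissible}
\CC_q(W_{q(N+1)-1})\subset W_N\qquad(q\gg0).
\end{equation}
Here we use the inclusions $R_{m,j}\subset R_{m,j-1}$ and omit $S$. Let $c$ be the least integer such that the ratios of $W_c$ contain a separating transcendence basis.

\begin{proposition}\label{prop:fibration}
We have $c\to\infty$. There is a subfield $\kappa$ such that $K/\kappa$ is regular of dimension $d\geq1$ and has a bounded smooth projective model $F$. Moreover:
\begin{enumerate}[label=(\arabic*)]
\item for large $q$ there are $m_h=o(c)q$ and $h\neq0$ with $\kappa h\subset\kappa^qW_{m_h}$;
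\item $\deg(\sigma/\sigma')=O(m/c)$ for nonzero $\sigma,\sigma'\in\bar\kappa W_m$;
\item for a bounded $\kappa$-subspace $V_1\subset K$, there are $c\leq m=O(c)$ and $0\neq\sigma\in\kappa W_m$ with $\sigma V_1\subset\kappa W_m$.
\end{enumerate}
\end{proposition}

By (1) and \eqref{eq:relative}, the map $\CC_q(h\,\cdot\,)$ preserves $\kappa R$, and its relative version preserves $\bar\kappa R$.

\begin{proof}
\emph{Step 1. Frobenius roots.} Choose $\sigma_0,\dots,\sigma_n\in W_c$ so that the $y_j=\sigma_j/\sigma_0$ form a separating basis, and take $\omega_0=dy$. Let $Y$ be a small smooth affine model on which $y$ is \'etale and all sections are regular.

Let $\U$ be an algebraically closed field of infinite transcendence degree over $k$, and put $\WW_m=W_m\otimes_k\U$. A point of $Y(\U)$ is \emph{generic} if it lies over the generic point of $Y$. Generic points are conjugate under $\operatorname{Aut}(\U/k)$. Fix an admissible $N$ with $(n+1)c\leq N=O(c)$.

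For $g\in K\otimes\U$, let $g^{[1/q]}$ be the smallest ideal $I$ with $g\in I^{[q]}$. It is generated by the elements $\phi_{\omega_0}(gy^\alpha)$ with $0\leq\alpha_j<q$ \cite{BMS}. We claim that
\begin{equation}\label{eq:root}
g^{[1/q]}\text{ is generated by elements of }\WW_N\qquad(g\in\WW_m,\ m\leq qc,\ q\gg0).
\end{equation}
Indeed, multiply $gy^\alpha\sigma_0^{n(q-1)}$ by a nonzero element of $W$ that brings the degree to $q(N+1)-1$. Such an element is a unit of $K\otimes\U$, and \eqref{eq:admissible} applies. Note also that at a generic point $x$,
\begin{equation}\label{eq:order}
\ord_x(g)/q-n\leq\ord_x g^{[1/q]}\leq\ord_x(g)/q .
\end{equation}

Next, $W_{N+c}$ is birational. Suppose $x\neq x'$ are generic and $y(x)=y(x')$. Apply $\CC_q$ to $u\prod_j(\sigma_j-y_j(x)\sigma_0)^{q-1}$, where $u$ has the complementary degree and $u(x)\neq0=u(x')$. The result lies in $\WW_N$ and separates the two points. If $c$ were bounded, then $W_{N+c}=R_{N+c,\lceil(N+c)/r\rceil}$, which gives (i). Hence $c\to\infty$.

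\emph{Step 2. The equivalence relation.} For generic $x$, let $\fb_x(\theta)$ be the ideal generated by $\{g\in\WW_N:\ord_xg\geq\theta\}$, and let $Z_x(\theta)$ be its zero set. Suppose that $y\in Z_x(\theta)$ is generic, that $g\in\WW_N$, and that $\ord_xg\geq\Theta\geq2(\theta+n)N/c$. Put $a=\lceil q(\theta+n)/\Theta\rceil$. By \eqref{eq:root} and \eqref{eq:order}, $(g^a)^{[1/q]}\subset\fb_x(\theta)$. Thus $g^a\in\mathfrak m_y^{[q]}$, and letting $q\to\infty$ gives
\begin{equation}\label{eq:propagate}
\ord_yg\geq\Theta':=\Theta/(\theta+n).
\end{equation}

The dimension of $Z_x(\theta)$ at $x$ increases with $\theta$. Choose a fixed integer $\theta$ and a sequence $\Theta\to\infty$ for which it has the same value $d$. Let $G$ be a $d$-dimensional component of $Z_x(\theta)$ through $x$. For generic $y\in G$, \eqref{eq:propagate} gives $Z_y(\theta)\subset Z_x(\Theta)$. So $Z_y(\theta)$ agrees with $G$ near $y$ when $y$ is general in $G$.

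By conjugacy, $Z_x(\theta)$ has a unique component $G=G_x$ through $x$, this component is smooth at $x$, and $G_y=G_x$ for general $y\in G_x$. Let $(\OO,\fp)$ be the local ring of $Y_\U$ at the generic point of $G$. The sections defining $Z_x(\Theta)$ lie in $\fp^{\lceil\Theta'\rceil}$ and generate a $\fp$-primary ideal.

\emph{Step 3. Socle elements.} Let $I\subset\OO$ be a proper ideal containing $\fp^J$, with $J$ fixed. Take a product of the sections just described, of maximal length among those outside $I^{[q]}$. It has at most $q(J+n)/\Theta'$ factors. Modulo $I^{[q]}$ it is killed by a power of $\fp$ independent of $q$. Multiplying by a section whose degree is bounded independently of $q$, we obtain
\begin{equation}\label{eq:socle}
g\in\WW_m,\qquad m=o(c)q,\qquad g\notin I^{[q]},\qquad \fp g\subset I^{[q]}.
\end{equation}

If $d=0$, take $I$ of colength two, and apply \eqref{eq:admissible} to a unit multiple of $g$. This gives a section in $\fp\setminus I$ of an admissible degree $N'=o(c)$. As $I$ varies, we see that $W_{N'}$ contains a separating basis among its ratios. This contradicts the choice of $c$, so $d\geq1$.

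\emph{Step 4. Separability.} Put $\fb=\fb_x(\theta)\OO$ and $j=\theta^n$. The image of $\WW_N$ in $\OO/\fb$ has dimension at most $j$. We claim $\fp^j\subset\fb$. Otherwise choose $z_1,\dots,z_j\in\fp$ with product outside $\fb+\fp^{j+1}$. Let $I\supset\fb+\fp^{j+1}$ be maximal among the ideals avoiding this product.

The ideals $I_l=(I:z_1\cdots z_l)$, $0\leq l\leq j$, are proper, irreducible and strictly increasing. By \eqref{eq:socle} and \eqref{eq:root}, each $(I_l:\fp)\setminus I_l$ contains an element of $\WW_N$. Since $(I_l:\fp)\subset I_{l+1}$ for $l<j$, these $j+1$ elements are independent modulo $\fb$. This contradiction proves the claim.

Thus $\OO/\fb$ has bounded length, less than $p$. The ideal $\fb_x(\theta)$ is defined over $k(x)$, and geometric multiplicities are powers of $p$. It follows that $G$ is defined over $k(x)=K$. Let $\kappa\subset K$ be its field of definition. If $y$ is a generic point of $G$ over $k(x)$, then $G_y=G_x$, so the isomorphism $k(x)\simeq k(y)$ fixes $\kappa$. Hence $K=\kappa(G)$, a regular extension.

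For (1), repeat Step 3 over $\kappa$ with $I=\fp$. This is possible because vanishing to a given order along $G$ is a $\kappa$-rational condition. The quotient by $\fp^{[q]}$ is now $K\otimes_{\kappa^q}\kappa$. If $t$ is a $p$-basis of $\kappa$, its socle is spanned over $K$ by
\[
\prod_j(t_j\otimes1-1\otimes t_j)^{q-1}=\sum_\alpha t^{q-1-\alpha}\otimes t^\alpha.
\]
Compare the coefficients of $1\otimes t^\alpha$ in \eqref{eq:socle}. We get $h\neq0$ with $ht^{q-1-\alpha}\in\kappa^qW_m$ for all $\alpha$, which is (1).

\emph{Step 5. Degrees.} By (1) and \eqref{eq:relative}, statement \eqref{eq:root} also holds for the restrictions to $G$, provided $m\leq qc/2$. Let $g\in\WW_m$ have order $\ell$ at $x$ after restriction to $G$. Apply \eqref{eq:order} to the powers $g^a$ with $a\leq qc/2m$. Every interval of length $n+2$ in $[0,\ell c/2m]$ then contains the order of an element of $\WW_N|_G$. This space has bounded dimension, so $\ell=O(m/c)$. Therefore
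\[
\dim_\kappa\kappa W_m=O\bigl((1+m/c)^d\bigr).
\]
In particular, the birational image of $G$ under $\kappa W_{N+c}$ has bounded degree. Let $F$ be a bounded resolution of it. Then (3) follows by expressing $V_1$ in the homogeneous coordinates.

For (2), let $M$ and $H_0$ be the free parts of $\langle\sigma,\sigma'\rangle$ and $W_{N+c}$ on a common model of the fibre. The dimension bound gives
\[
cm^{d-1}M\cdot H_0^{d-1}\leq(cM+mH_0)^d=O(m^d).\qedhere
\]
\end{proof}

\section{The Calabi--Yau structure on the fibre}\label{sec:fibre}

Fix $q$ and $h$ as in Proposition~\ref{prop:fibration}(1). We identify forms with relative forms by dividing by a fixed $\omega_T=d\log t$.

\subsection{The coefficients}
For a prime divisor $P$ on a bounded smooth projective model $F/\kappa$, put
\[
\Phi(P)=\sup\{a_\Omega(P):\Omega\text{ an $s$-section}\}>0.
\]
For $0\neq\sigma\in\kappa W_m$, put $\epsilon_P(\sigma)=m\bigl(\Phi(P)-a_{\sigma^{-1/m}}(P)\bigr)\geq0$. A single general section nearly attains the supremum at any given finite set of divisors. Proposition~\ref{prop:fibration}(2) therefore gives
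\begin{equation}\label{eq:defect}
\sum_P\epsilon_P(\sigma)\deg P=O(m/c).
\end{equation}

\begin{lemma}\label{lem:coefficients}
There are $e_P\geq0$ with $\sum e_P\deg P=O(1)$ and $\Phi(P)\leq1+e_P$. If $e_P<1/4$, then $\Phi(P)=1$ or $\Phi(P)\leq1-1/2r$.
\end{lemma}
\begin{proof}
Choose sections $z_0,\dots,z_d$ of a bounded very ample divisor with no common zero. Choose $\sigma$ with $\sigma z_j\in\kappa W_{O(c)}$ for all $j$. Put
\[
e_P=d\max_j\epsilon_P(\sigma z_j)+\epsilon_P(h)/(q-1).
\]
The bound on the sum follows from \eqref{eq:defect}. Fix $P$, and renumber so that $z_0$ does not vanish along it.

For $\rho=fT^mS^j\in\kappa R$ put
\[
\nu(\rho)=\ord_Pf-mA_{\omega_0}(P)-jr\mu(P),\qquad [\rho]=(m,j,\nu(\rho))\in\Z^3.
\]
Let $\mathfrak C$ be the closed cone spanned by these vectors and $(0,0,1)$. For $t$ near $s$, its lower boundary over $(1,t/r)$ is $-\Phi_t$, where $\Phi_t$ is concave and $\Phi_s=\Phi(P)$. Put
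\[
u_1=(1,0,0)-d[\sigma z_0]-[h]/(q-1).
\]
We claim that
\begin{equation}\label{eq:saturation}
u\in\Z^3,\quad u+u_1\in\operatorname{int}\mathfrak C\quad\Longrightarrow\quad u\in\mathfrak C .
\end{equation}

Let $Q$ be a large power of $q$, and put $h_Q=h^{(Q-1)/(q-1)}$. Then $\kappa h_Q\subset\kappa^QR$. The ring $\OO_{F,P}$ is spanned over its $Q$-th powers by the sets $\kappa(z/z_0)^\alpha f_l$, where $0\leq\alpha_j<Q$ and the finitely many $f_l$ are independent of $Q$. Fix $0\neq\rho_0\in R$ with all $\rho_0f_l\in R$.

The hypothesis in \eqref{eq:saturation} provides $\rho\in\kappa R$ such that $g=\rho\rho_0h_Q(\sigma z_0)^{d(Q-1)}$ has bidegree $(Qm+Q-1,Qj)$ and $\nu(g)\leq Qk$, where $u=(m,j,k)$. The least value of $\nu$ on $\CC_Q(g\OO_{F,P})$ is $\lceil\nu(g)/Q\rceil\leq k$. It is attained on the spanning set above, hence by an element of $\kappa R$. This proves \eqref{eq:saturation}.

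Take $t<s$ at which $\Phi_t$ is differentiable, with tangent line $\alpha-t\theta$. Since $VS^{-1}\subset R$, we have $\theta\geq0$. The supporting functional is
\[
\lambda(m,j,k)=k+m\alpha-jr\theta,
\]
and $\lambda(u_1)\geq\alpha-e$, where $e\to e_P$ as $t\to s$. Let $\gamma>0$ belong to $\lambda(\Z^3)$, and choose $u$ with $\lambda(u)=-\gamma$. Add to $u$ lattice points which go to infinity and whose distance to the boundary ray tends to zero. If $\alpha-e>\gamma$, the resulting points contradict \eqref{eq:saturation}. Hence $\alpha\leq\gamma+e$.

Taking $\gamma=1$ gives $\Phi_t\leq1+e$. Suppose $e<1/4$. Then either $\alpha\leq1/2$, or $\alpha$ generates $\lambda(\Z^3)$. In the second case $\alpha=1$ and $r\theta\in\Z$. Now let $t\to s$.
\end{proof}

\subsection{The limiting form}

\begin{proposition}\label{prop:CY}
There are a bounded log smooth model $(F,\Sigma)$, a reduced divisor $E\leq\Sigma$, and a bounded relative form $\omega$ of bounded index with the following properties. The space $V$ defines a free linear system on $F$, and $\Sigma$ is the support of a bounded very ample divisor $H$. Moreover:
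\begin{enumerate}[label=(\arabic*)]
\item the divisors $M=\sum\mu(P)P$ and $\bar\Delta=-\Div\omega-M$ are supported on $\Sigma$, and $\bar\Delta\leq\Sigma$;
\item every $s$-section $\Omega$ satisfies $\deg(\Omega/\omega)=o(1)$, uniformly in $\Omega$, and $a_\Omega(P)\leq1$ for $P\not\subset E$;
\item over any extension of $\kappa$, the functions in $\BB_m=H^0(F\setminus E,mH)$ have degree $O(m)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1. Bounded support.} Put $\Delta_0=\sum(1-\Phi(P))P$. For an $s$-section $\Omega$, \eqref{eq:defect} gives
\begin{equation}\label{eq:boundary}
-\Div\Omega=sM+\Delta_0+\Delta_1,\qquad\Delta_1\geq0,\quad\deg\Delta_1=O(1/c).
\end{equation}
By Lemma~\ref{lem:coefficients}, the negative part of $\Delta_0$ has bounded degree. Since $K_F$ is bounded, so are the degrees of $M$ and of the positive part. The lemma then bounds the support of $\Delta_0$.

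Pass to a bounded log resolution of these divisors and of $V$, and enlarge the boundary to the support $\Sigma$ of a very ample $H$. The preceding bounds hold on the new model. Let $\bar\Delta\leq\Sigma$ be the coefficientwise limit of $\Delta_0$. Intersecting \eqref{eq:boundary} with products of bounded very ample divisors and using the Hodge index theorem, we get $K_F+\bar\Delta+M\equiv0$.

Work over $\bar\kappa$. Write $\bar a$ for the log discrepancy of $(F,\bar\Delta)$, which is linear on the cones of the skeleton. Call a fixed toroidal divisor $P$ over $(F,\Sigma)$ \emph{good} if $\bar a(P)\in\Q$ and $a_\Omega(P)\leq1$ for all $s$-sections. The components of $\Sigma$ with $\bar a=0$ are good.

\emph{Step 2. Good divisors control degrees.} We claim that a fixed finite set $\mathcal G$ of good divisors satisfies
\begin{equation}\label{eq:good}
\deg f=O\Bigl(\max_{P\in\mathcal G}\max\{0,-\ord_Pf\}\Bigr)\qquad\bigl(f\in\OO(F\setminus\Sigma)\bigr).
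\end{equation}
Otherwise a diagonal argument gives a rational power $f$ of a regular function with $\deg f=1$ and $\ord_Pf\geq-o(1)$ for every good $P$.

Choose $\sigma\in\kappa W_m$ with $c\leq m=O(c)$ and $\sigma H^0(F,H)\subset\kappa W_m$. Put $\Omega=\sigma^{-1/m}$ and $\sigma_*=\sigma S^{sm/r}$. Along some component $P$ of $\Sigma$, the pole order of $f$ is bounded away from zero. A supporting functional of the cone $\mathfrak C$ of Lemma~\ref{lem:coefficients} at $t=s$ is a valuation $w_0\geq0$ on $\bar\kappa R$. It satisfies $w_0(\sigma_*)=\epsilon_P(\sigma)=O(1)$. So $w_0(\sigma_*f^b)<0$ for a fixed $b$.

Apply Lemma~\ref{lem:M} to $\bar\kappa R$, the operator $\CC_q(h\,\cdot\,)$, and a power of $\sigma_*f^b$. We obtain $w$ with $0\leq w(\sigma_*)<-bw(f)$. Put
\[
\alpha=\bar A_{\omega_0}(w)+w(T),\qquad\theta=-w(S)/r-\mu(w)\geq0 .
\]
Let $\gamma$ be a positive value of $w$. Multiplication by a $q$-th power moves any value into $(0,q\gamma]$, so \eqref{eq:M} gives
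\begin{equation}\label{eq:gamma}
(q-1)\alpha\leq q\gamma+w(h).
\end{equation}
In particular $\eta=\eta(w)$ is finite. Let $w_\xi$ be the retraction of $w$, and normalize $w$ by $|\xi|+\eta=1$, where $|\xi|=\sum\xi_P$.

By Lemma~\ref{lem:izumi}, $w(g)=O(\deg g)$ for every rational function $g$. Hence $w(\sigma_*)=O(1)$. Since $w(S)\leq0$, Proposition~\ref{prop:fibration}(2) gives $w(h)=O(m_h/c)=o(q)$. Also $w(\sigma_*)\geq w(H)\geq|\xi|$. Finally, \eqref{eq:boundary} gives
\begin{equation}\label{eq:alpha}
\alpha=\bar A_\Omega(w)+s\mu(w)+s\theta+w(\sigma_*)/m=\eta+\bar a(\xi)+s\theta+o(1).
\end{equation}
To reach a contradiction, it suffices to show that $|\xi|$ is bounded away from zero and $w(f)\geq-o(1)$. The latter holds whenever $\bar a(\xi)=o(1)$, because $w(f)\geq\sum\xi_P\ord_Pf$.

If $\alpha=o(1)$, then $\eta$ and $\bar a(\xi)$ are $o(1)$, and we are done. Otherwise \eqref{eq:gamma} shows that the value group is $\gamma\Z$, with $\gamma$ bounded away from zero. A discrete valuation ring of a function field admitting a nonzero $q^{-1}$-linear map is divisorial \cite{DS}. So $\alpha$, $\eta$, $r\theta$ and the $\xi_P$ lie in $\gamma\Z$, and \eqref{eq:gamma} forces $\alpha=\gamma$. Since $w(f)<0$, we have $|\xi|\geq\gamma$.

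If $\eta>0$, then \eqref{eq:alpha} gives $\bar a(\xi)=o(1)$. If $\eta=0$, then $w=w_\xi$, and $w/\gamma$ is a multiple of a fixed toroidal divisor. The first equality in \eqref{eq:alpha}, applied to an arbitrary $s$-section, gives $a_\Omega(w/\gamma)\leq1$. The second gives $\bar a(w/\gamma)=1-\theta/\gamma\in\Q$. The divisor is therefore good, and again $w(f)\geq-o(1)$. This proves \eqref{eq:good}.

\emph{Step 3. Rationality and torsion.} Let $\Xi\equiv0$ be an integral divisor on $\Sigma$ whose pullback has coefficient zero along $\mathcal G$. For a fixed multiple $H'$ of $H$, the system $|l\Xi+H'|$ is nonempty for every fixed $l\in\Z$. By \eqref{eq:good}, its sections have degree bounded independently of $l$. They vanish along the negative part of $l\Xi+H'$, so $\Xi=0$. Thus $\bar\Delta$ is the unique solution of a rational linear system, namely $K_F+\bar\Delta+M\equiv0$ together with the values of $\bar a$ on $\mathcal G$. It is therefore rational.

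Enlarge $\mathcal G$ by its Galois conjugates and extract it by a toroidal blow-up. Enlarge $\Sigma$ again to support a very ample divisor. Let $E$ be the union of the components that are not good. Then \eqref{eq:good} gives (3), so $E$ has numerical dimension zero over the ultraproduct.

The negative part $\bar\Delta^-$ is supported on $E$. Let $M'$ be a general member of the free system $|rM|$. Then $K_F+\bar\Delta^++M'/r\equiv\bar\Delta^-$. By (Z1), this divisor has a good minimal model, on which $\bar\Delta^-$ is contracted. Hence $K_F+\bar\Delta+M\sim_\Q0$, which defines $\omega$. Assertion (2) follows from \eqref{eq:boundary}.
\end{proof}

\section{Descent to the base}\label{sec:descent}

\subsection{The moduli part}
We first replace $V$ by its generic member. Let $f=\sum z_jf_j$, where the $f_j$ form a basis of $V$ and the $z_j$ are new variables. A hat denotes the Gauss extension with all $z_j$ of weight zero, so $\hat w(f)=-r\mu(w)$. Let $k_1$ be the algebraic closure of $\kappa(z)$, and put $L=K\otimes_\kappa k_1$.

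Choose $\epsilon\to0$, the reciprocal of an integer, so slowly that $1-s$ and the degrees in Proposition~\ref{prop:CY}(2) are $o(\epsilon)$. For an $s$-section $\Omega$ of index prime to $p$, define relative forms
\[
\omega'=\omega f^{-1/r},\qquad\Omega'=\Omega f^{-s/r},\qquad\Omega''=\omega'(\Omega'/\omega')^{1/\epsilon}.
\]
The divisors of $\omega'$ and $\Omega'$ are nonpositive off $E$. The same holds for $\Omega''$. Indeed, it differs from $\omega'$ by $o(1)$ where $\omega'$ has a pole, and elsewhere its coefficient is a positive multiple of that of $\Omega'$. Consequently
\begin{equation}\label{eq:Bstable}
\phi_{\omega'}(\BB_{qm})\subset\BB_m,\qquad\phi_{\Omega''}(\BB_{qm})\subset\BB_m .
\end{equation}
Moreover, $\omega'/\Omega''$ has degree $o(1)$ and is regular off $\Sigma\cup\Div f$.

\begin{lemma}\label{lem:moduli}
After an extension of $\kappa(z)$ of bounded degree, a modification of $(F,\Sigma\cup\Div f)$ is a fibre of a fixed semistable family. The function $\bar A_{\omega'}$ is linear with fixed coefficients on the faces of $\Sk(\bar v)$. There are a fixed $r'$ and a finite-dimensional $k$-space $\tilde V\subset\kappa(z)$ such that, for every valuation $\bar v$ of $k_1$,
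\[
\inf_{w\mid\bar v}\bar A_{\omega'}(w)=\min_{\Sk(\bar v)}\bar A_{\omega'}=\frac1{r'}\max_{g\in\tilde V}\bigl(-\bar v(g)\bigr).
\]
\end{lemma}
\begin{proof}
Over the ultraproduct, the pair and $\omega'$ are defined over a finitely generated field. By the last paragraph of Section~\ref{sec:fibre}, the lc sub-pair defined by $\omega'$ has a crepant model with effective boundary. By (Z2) and (Z3), it therefore has a semistable model over a projective base on which the moduli part descends to a semiample divisor $M_0$. Include the divisor of $\omega'$ in the boundary, and spread everything out over some $\Z[1/m]$.

The first equality holds because $\bar A_{\omega'}(w)=\eta(w)+\bar A_{\omega'}(w_\xi)$. The minimum depends only on the stratum containing the centre of $\bar v$ and on the numbers $\bar v(t_a)$. It is a piecewise linear function of these numbers, the same in every characteristic. For toroidal divisors in characteristic zero it is the coefficient of the moduli part, by the definition through lc thresholds. Hence it always equals $\bar v(M_0)$.

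Evaluate generators of a free multiple of $M_0$ at our point of the base. This gives the required formula with elements $g_j$ of the bounded extension of $\kappa(z)$. The infimum depends only on $\bar v|_{\kappa(z)}$. By Gauss's lemma, we may take $\tilde V$ to be spanned by the coefficients of the norm of $\sum u_jg_j$, with the $u_j$ variables.
\end{proof}

For a prime divisor $Q$ of $\operatorname{Spec}\kappa[z]$, let $D_Q$ be the valuation along $F\times Q$. The exponent of $f$ in $\omega'$ and in $\Omega''$ is negative, so
\begin{equation}\label{eq:DQ}
A_{\omega'}(D_Q)\leq0,\qquad A_{\Omega''}(D_Q)\leq0.
\end{equation}
By \eqref{eq:absgeo}, it follows that $\tilde V\subset\kappa[z]$. Let $V'\subset\kappa$ be the span of the coefficients, with associated function $\mu'$. For a valuation $v$ of $\kappa$, write $\Sk(v)$ for the skeleton over an extension of $\hat v$ to $k_1$. Then
\begin{equation}\label{eq:mu}
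\mu'(v)=\min_{\Sk(v)}\bar A_{\omega'},\qquad A_\omega(D)+\mu(D)\geq\mu'(D|_\kappa)
\end{equation}
for every divisorial valuation $D$ of $K$. The inequality is \eqref{eq:absgeo} for $\hat D$. Let $\Min(v)\subset\Sk(v)$ be the set where the minimum is attained.

\subsection{Minimizing valuations}

\begin{lemma}\label{lem:minimum}
The infimum $\iota(v)$ of $\bar A_{\Omega''}$ over all extensions of $\hat v$ to $L$ equals its infimum over $\Min(v)$.
\end{lemma}
\begin{proof}
We first show that a local minimum of $\bar A_{\omega'}$ on $\Sk(v)$ is global. Suppose that $w_1,w_2\in\Sk(v)$ and $\bar A_{\omega'}(w_2)<\bar A_{\omega'}(w_1)$. By Lemma~\ref{lem:izumi} and Proposition~\ref{prop:CY}(3), $|w_1-w_2|\leq Cm$ on $\BB_m$.

For small $t>0$, let $G_m^\lambda$ be the additive span of the $g\in\BB_m$ with $(1-t)w_1(g)+tw_2(g)\geq\lambda$. By \eqref{eq:Bstable}, Corollary~\ref{cor:M} applies with
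\[
\alpha=(1-t)\bar A_{\omega'}(w_1)+t\bar A_{\omega'}(w_2),\qquad w_0=w_1,\qquad b_0=tC.
\]
Given $g_1=1,g_2,\dots,g_l\in\BB_m$, apply it to $g=\prod g_j\in\BB_{lm}$ with $\tau\ll t$. We get $w$ with $\bar A_{\omega'}(w)<\bar A_{\omega'}(w_1)$. Each number $w(g_j)+bm-w_1(g_j)$ is at least $-tCm$, and their sum is at most $tClm+\tau$. Thus $b\to0$ and $w(g_j)\to w_1(g_j)$ as $t\to0$. Retracting such valuations shows that $w_1$ is not a local minimum.

Since $\deg(\omega'/\Omega'')=o(1)$, Lemma~\ref{lem:izumi} shows that retraction does not increase $\bar A_{\Omega''}$. It also shows that $\bar A_{\Omega''}-\bar A_{\omega'}$ is $o(1)$-Lipschitz on each face.

A point outside $\Min(v)$ lies on a closed face on which it does not minimize $\bar A_{\omega'}$. Move it to the nearest minimizer on that face. By Hoffman's bound for linear inequalities, the distance moved is at most a fixed multiple of the decrease in $\bar A_{\omega'}$; the multiple is fixed because only finitely many coefficient matrices occur. So $\bar A_{\Omega''}$ decreases too. After finitely many moves we reach $\Min(v)$.
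\end{proof}

\begin{lemma}\label{lem:choice}
Let $v$ be an Abhyankar valuation of $\kappa$, and let $\DD_0\subset\DD$ be finite. There is an $s$-section $\Omega$ of index prime to $p$, strict on $\DD_0$, such that
\[
A_{\omega_T}(v)+\inf_{\Sk(v)}\bar A_{\Omega'}\geq0,
\]
with strict inequality if $v$ is nontrivial.
\end{lemma}
\begin{proof}
Let $\bar v$ be the chosen extension of $\hat v$. In each chart, consider the valuations of $L$ extending the Gauss valuation of $k_1(x)$ with weights $\xi$ over $\lambda\bar v$. Here $\lambda\geq0$ and $\lambda+\sum|\xi_j|=1$, and we take $\lambda=0$ if $v$ is trivial. These valuations form a compact set $\mathcal K$. By (F3), the continuous function
\[
\lambda A_{\omega_T}(v)+\bar A_{\Omega'}(w)
\]
on $\mathcal K$ equals $A_{\Omega\wedge dz}(w|_{K(z)})-\frac srw(f)$. By homogeneity, it suffices to make it positive on $\mathcal K$.

Fix $w\in\mathcal K$. Let $f_1$ have the least value among the $f_j$, and put $\ell=f/f_1$, so that $w(\ell)\geq0$. Apply (F1) to a log basis of $w|_K$ followed by $\ell,z_2,z_3,\dots$. Our function is then at least
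\[
a_\Omega(w|_K)+(1-s/r)w(\ell).
\]
This is positive for a suitable $\Omega$, unless $w|_K$ is trivial and $w(\ell)=0$. In that case the function is the log discrepancy of a nontrivial valuation centred on a smooth variety, and is again positive.

By compactness, finitely many sections $\sigma_j\in W_m$ suffice for all of $\mathcal K$. A general $k$-linear combination of them has value $\min_jw(\sigma_j)$ at every point of $\mathcal K$. Indeed, it has at least this value, and the weighted sum of the values over a given Gauss valuation is computed by the norm to $k_1(x)$. The finitely many coefficients of the norm have their generic values, which forces equality. Finally, take a high power of this combination and multiply it by a section that is strict on $\DD_0$, choosing the total degree prime to $p$.
\end{proof}

On $\Min(v)$ we have $\epsilon\bar A_{\Omega''}=\bar A_{\Omega'}-(1-\epsilon)\mu'(v)$. For $\Omega$ as in Lemma~\ref{lem:choice}, we conclude that
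\begin{equation}\label{eq:iota}
A_{\omega_T}(v)+\epsilon\,\iota(v)+(1-\epsilon)\mu'(v)\geq0,
\end{equation}
with strict inequality for nontrivial $v$.

\subsection{Positivity}
The divisor of $\Omega''$ has unbounded support, so (Z2) does not apply to it. The next proposition provides the positivity we need.

Let $Z$ be a normal projective model of $\kappa(z)$. Let $\mathcal E$ be a set of divisorial valuations of $K(z)$, nontrivial on $\kappa(z)$, with a member above every prime divisor of $Z$. Assume that it differs by a finite set from the vertical prime divisors of a model over $Z$.

\begin{proposition}\label{prop:positivity}
There is a finitely supported $b:\mathcal E\to\R_{\geq0}$, independent of $\Omega$, with the following property. If $\iota(v)$ is finite and $\tau>0$ is rational, there is $\sigma\in\kappa(z)^*\otimes\Q$ such that
\[
D(\sigma)\geq-A_{\Omega''}(D)-\tau b(D)\quad(D\in\mathcal E),\qquad-\hat v(\sigma)\geq\iota(v)-2\tau .
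\]
\end{proposition}
\begin{proof}
\emph{Step 1. Coefficients.} Choose a separating basis $y$ of $K/\kappa$. For $g\in\BB_m$ with $m\geq1$, let $Q$ be the power of $p$ with $m<Q\leq pm$. Write
\[
g=\sum_{0\leq\alpha_j<Q}g_\alpha^Qy^\alpha,\qquad g_\alpha=\phi_{d\log y}(gy^{-\alpha}).
\]
By Proposition~\ref{prop:CY}(3), the poles of the $g_\alpha$ are bounded by a divisor independent of $m$ and $g$. Let $e_l$ be a $\kappa$-basis of the sections of that divisor. Then
\begin{equation}\label{eq:expansion}
g=\sum c_{\alpha l}\,e_l^Qy^\alpha,\qquad c_{\alpha l}\in k_1.
\end{equation}

Let $D\in\mathcal E$, and let $\bar u$ extend $D|_{\kappa(z)}$. On the span of the $e_l$, the norm $D_{\bar u}$ differs from the coordinate norm by a constant depending on $D$. This is the equivalence of norms over the completion of $\kappa(z)$, where $D$ remains a divisorial valuation. For almost all $D$ the constant is zero, as are $D(y_j)$ and $A_{d\log y}(D)$. Thus \eqref{eq:tensor} gives a finitely supported $b\geq0$ with
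\[
\bar u(c_{\alpha l})\geq D_{\bar u}(g)-mb(D)/2 .
\]
Enlarge $b$ so that a fixed $\kappa$-rational basis of $\BB_1$, containing $1$, satisfies $D\geq-b(D)/2$.

\emph{Step 2. A stable filtration.} For rational $m,j\geq0$, let $\chi(m,j)$ be the supremum of $-\hat v(\sigma)$ over the $\sigma\in\kappa(z)^*\otimes\Q$ with
\[
D(\sigma)\geq-mb(D)-jA_{\Omega''}(D)\qquad(D\in\mathcal E).
\]
The function $\chi$ is homogeneous and nondecreasing in $m$. It is at most $C(m+j)$, since $Z$ is projective. Put $\alpha=\iota(v)-\tau$ and suppose that $\chi(\tau,1)<\alpha$. Then $\chi(m,j)\leq\alpha j+Cm$ for all $m$ and $j$, after enlarging $C$. Define
\[
\mathcal A_{m,j}=\{g\in\BB_m: D_{\bar u}(g)\geq-mb(D)/2-jA_{\Omega''}(D)\text{ for all }D,\bar u\}.
\]
By \eqref{eq:tensor} and \eqref{eq:Bstable}, $\phi_{\Omega''}(\mathcal A_{qm,j})\subset\mathcal A_{m,(j+q-1)/q}$.

Let $\bar v$ extend $\hat v$ to $k_1$. The coefficients $c_{\alpha l}$ of an element of $\mathcal A_{m,j}$ satisfy the inequalities defining $\chi(m,j)$ at every $\bar u$. So does the $l$-th root of the $l$-th elementary symmetric function of the conjugates of any such coefficient. Hence each coefficient has $\bar v$-value at least $-\chi(m,j)$. By \eqref{eq:expansion}, any extension $w_0$ of $\bar v$ satisfies $w_0\geq-\alpha j-C'm$ on $\mathcal A_{m,j}$. This also holds for $m=0$, since $\BB_0=k_1$.

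Let $G_m^\lambda$ be the additive span of the products $ag$ with $a\in k_1$, $g\in\mathcal A_{m,j}$ and $\bar v(a)-\alpha j\geq\lambda$. These groups satisfy the hypotheses of Corollary~\ref{cor:M}. We get an extension $w$ of $\bar v$ with $\bar A_{\Omega''}(w)<\iota(v)$, a contradiction. Therefore $\chi(\tau,1)\geq\iota(v)-\tau$.
\end{proof}

\subsection{The system on the base}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Replacing $V'$ by a power, assume that $r'$ is divisible by $r$ and by the index of $\omega$. Let $\DD'$ consist of the nontrivial restrictions $D|_\kappa$, for $D\in\DD$, and put
\[
\beta'(u)=\max\{\beta(D)+A_\omega(D): D\in\DD,\ D|_\kappa=u\}.
\]
The generic fibre is geometrically integral. So $\DD'$ differs by a finite set from the prime divisors of a model, and $\beta'$ has finite support. By \eqref{eq:mu}, $\beta'\geq\mu'$. We will show that this system is $(1-\epsilon)$-Fano. The normalization $1\in V'$ is arranged afterwards, by replacing $V'$ and $\omega$ with $V'/g$ and $\omega g^{1/r'}$ for some $0\neq g\in V'$.

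\emph{Lifting sections.} Suppose that $D\in\DD$ is trivial on $\kappa$. Choose $\Omega$ by Lemma~\ref{lem:choice} for the trivial valuation. Then $A_{\Omega''}(\hat D)\geq0$ by \eqref{eq:absgeo} and \eqref{eq:iota}. This says that $(1-\epsilon)(A_\omega+\mu)(D)\leq a_\Omega(D)$. Since $1-\epsilon\leq s$ and $\beta\geq\mu$, we get
\[
(1-\epsilon)\bigl(A_\omega(D)+\beta(D)\bigr)\leq A_\Omega(D)+s\beta(D)\leq1.
\]
The number $A_\omega(D)+\beta(D)$ lies in $\frac1{r'}\Z$, so it is at most one. Together with the definition of $\beta'$, this shows that $1$-sections lift to $1$-sections. By \eqref{eq:mu}, lc sections lift to lc sections.

\emph{The Fano property.} Let $v$ be a nontrivial Abhyankar valuation of $\kappa$. Choose $\mathcal E$ to contain all the $D_Q$ and all $\hat D$ with $D\in\DD$ nontrivial on $\kappa$. Fix $0\neq P\in\kappa[z]$ with $D_Q(P)\geq b(D_Q)$ for all $Q$. Choose $\Omega$ by Lemma~\ref{lem:choice}. Require it to be strict where $b(\hat D)\neq0$ or $\hat D(P)\neq0$, and above a prescribed finite subset of $\DD'$.

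Take $\sigma$ from Proposition~\ref{prop:positivity}. By \eqref{eq:DQ}, $\sigma P^\tau$ is a positive rational power of a polynomial in $\kappa[z]$. Let $\sigma_0$ be the same power of a coefficient of least $v$-value, and put $\Omega_T=\omega_T\sigma_0^{-\epsilon}$. For $D\in\DD$ with nontrivial restriction $u$, we get
\begin{align*}
A_{\Omega_T}(u)&\leq A_{\omega_T}(u)+\epsilon A_{\Omega''}(\hat D)+\tau C_D\\
&=a_\Omega(D)-(1-\epsilon)(A_\omega+\mu)(D)+\tau C_D,
\end{align*}
where $C_D=b(\hat D)+|\hat D(P)|$. Therefore
\[
A_{\Omega_T}(u)+(1-\epsilon)\bigl(\beta(D)+A_\omega(D)\bigr)\leq A_\Omega(D)+s\beta(D)+\tau C_D .
\]
For small $\tau$, the form $\Omega_T$ is a $(1-\epsilon)$-section, strict on the prescribed set. Finally,
\[
A_{\Omega_T}(v)+(1-\epsilon)\mu'(v)\geq A_{\omega_T}(v)+\epsilon\,\iota(v)+(1-\epsilon)\mu'(v)-C\tau,
\]
which is positive for small $\tau$ by \eqref{eq:iota}.
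\end{proof}

\section{Non-vanishing and complements}

\begin{proof}[Proof of Theorem~\ref{main:nv} and Corollary~\ref{main:cor}]
Let $\DD$ be the set of prime divisors on $X$, let $V=k$, and let $\beta$ record the coefficients of $B$. The $1$-sections correspond to divisors $B^+\geq B$ with $K_X+B^+\sim_\Q0$.

This system is $s$-Fano for every rational $s<1$. Indeed, let $\Gamma$ be a klt log Fano boundary and put $B_s=sB+(1-s)\Gamma$. Then $(X,B_s)$ is klt and $-(K_X+B_s)$ is ample. An effective $G\sim_\Q-(K_X+B_s)$ gives an $s$-section with polar divisor $B_s+G$. We can choose $G$ to contain prescribed divisors, or to avoid the generic point of the centre of a given valuation. By (F2), this gives both required conditions.

Suppose the theorem fails. Choose a sequence of pairs with $p>i$ and with no section in degree $r\cdot i!$. Apply Theorem~\ref{thm:reduction} repeatedly. After at most $n$ steps we reach case (i), which always holds in dimension zero. The resulting $1$-section of bounded index lifts to $X$, a contradiction. The corollary follows, since an effective numerically trivial divisor is zero.
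\end{proof}

For Theorem~\ref{main:comp} we use surface results, all uniform for $p>5$. Lc thresholds of generalized surface pairs with DCC data satisfy the ACC, and so do the coefficients of numerically trivial generalized lc surface pairs; see \cite{YYZ} and \cite[Section~3.5]{J1}. We also use \cite[Lemma~3.13 and Theorem~3.25]{J1}. These give a bounded monotonic complement for a generalized lc pair on $\PP^1$ or on a Fano type surface, provided that the boundary is hyperstandard, the nef part has bounded index, and the negative log divisor is nef.

\begin{proof}[Proof of Theorem~\ref{main:comp}]
Case (b) is immediate from Theorem~\ref{main:nv}. For (a), take a sequence of counterexamples and reduce to case (i) as above. The $1$-sections of the final system lift to $X$. So its dimension is at most two, and its spaces $R_{rm,m}$ are finite-dimensional. We must find an lc $1$-section of bounded index. In dimension zero there is nothing to prove.

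Take a smooth projective model $Y$ on which $V$ is free and every member of $\DD$ is a multiple of a prime divisor. Let $\mathbf M$ be the b-divisor given by $\mu$. Let $E$ be the union of the prime divisors having no multiple in $\DD$. Give the other prime divisors $P$ the coefficients
\[
\max\Bigl\{1-\frac{1-\beta(D)+\mu(D)}l: D=l\ord_P\in\DD\Bigr\},
\]
and call the resulting divisor $B_Y$. The klt condition gives $\beta-\mu\leq1$, so these coefficients lie in a fixed hyperstandard set. The boundary $-\Div\Omega-sM_Y$ of an $s$-section is at least $sB_Y$ off $E$.

In dimension one, finite-dimensionality gives $E=\emptyset$, and $\deg(K_Y+s(B_Y+M_Y))<0$. Since $s\to1$ and the possible degrees satisfy the DCC, $\deg(K_Y+B_Y+M_Y)\leq0$. The curve result applies.

In dimension two, $E$ is negative definite. Otherwise it would support a nonzero nef divisor, and some $R_{rm,m}$ would be infinite-dimensional. Thus the coefficients of the $s$-sections along $E$ are bounded below, say by $-C$. Consider the Zariski decomposition of the big divisor whose effective representatives are these sections. The klt condition says that its negative part, together with the prescribed boundary, is sub-klt. Perturbing the nef and big positive part gives a sub-klt $s$-section whose boundary $\Delta$ contains an ample divisor. We may assume that $\Delta$ has snc support.

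An MMP for $K_Y+\Delta^++sM_Y\equiv\Delta^-$ contracts $\Delta^-$ and no other curves. It ends on a surface $T$ of Fano type. Run a $-(K_T+B_T+M_T)$-MMP. The generalized klt Calabi--Yau pair $(T,\Delta_T+s\mathbf M)$ is crepant throughout. So on each model the threshold of $B+\mathbf M$ is at least $s$, and by the ACC it is at least one.

If the MMP ended with a Mori fibre space, then $K+t(B+M)$ would be numerically trivial on its fibres for some $t\in[s,1)$. Passing to a subsequence with $t$ strictly increasing contradicts the global ACC, or the degree count on a general fibre. So the MMP ends with $-(K+B+M)$ nef. The surface result gives a bounded complement. By the negativity lemma, its crepant pullback to $Y$ dominates $B_Y$ off $E$. This is an lc $1$-section, and Theorem~\ref{thm:reduction} lifts it to a complement on $X$.
\end{proof}

\end{document}
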